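# The finite basis problem for finite semigroups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a finite semigroup has a finite basis of identities. This settles Tarski's finite basis problem for semigroups and for monoids. The problem is $\Sigma^0_2$-complete, and it remains so for the Rees quotient monoids $M(\mathbf w)$ of single words in which each letter occurs at most six times. This also answers M. Sapir's question whether the set of finitely based finite sets of words is recursive. The proof develops the overlapping-variable words of Jackson and Lee into an encoding of edge-coloured graphs.

## 1. Introduction

An algebra is *finitely based* if all its identities follow from finitely many of them. Tarski asked whether this property of finite algebras is decidable. McKenzie [8] proved that it is not, and Willard [20] gave a second proof. Their algebras are not semigroups, and the problem for finite semigroups has remained open; see the surveys [17, 19]. It is recorded as open in October 2026 in [1], and the problem collection [2] calls it "probably the most famous and intriguing open problem in the theory of semigroup varieties".

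One special case has received particular attention. For a finite set $W$ of words, let $M(W)$ be the Rees quotient of the free monoid by the ideal of words that are not factors of members of $W$. Thus $M(W)$ consists of these factors and a zero. Perkins [9] showed that $M(W)$ can be nonfinitely based. M. Sapir asked whether one can decide, given $W$, if $M(W)$ is finitely based; see [17] and [15, Question 1].

The best previous results are as follows.

* It is decidable whether a finite semigroup is *inherently* nonfinitely based (M. Sapir [12]).
* The finitely based semigroups of order at most six are classified (see Lee, Li and Zhang [7], and [1]).
* The question for $M(W)$ is decidable when $W$ is a single word with at most two repeated letters, and for sets of 2-limited block-2-simple words (O. Sapir [14, 15, 16]). Jackson and O. Sapir [6] found chains of varieties generated by such monoids in which finitely and nonfinitely based varieties alternate.
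* The finite basis property is undecidable for semigroup varieties given by a recursive set of identities (Popov [10]). There the input is not a finite semigroup.

We answer both questions in the negative. Inputs of Turing machines are natural numbers.

**Theorem 1.1.** *From a Turing machine $T$ one can compute a word $\mathbf w_T$, in which each letter occurs at most six times, such that $M(\mathbf w_T)$ is finitely based if and only if $T$ halts on only finitely many inputs. This holds in both the semigroup and the monoid signature.*

**Corollary 1.2.**

1. *Neither the finitely based finite semigroups nor the nonfinitely based ones form a recursively enumerable set. The same holds for finite monoids and for the monoids $M(\mathbf w)$.*
2. *The set of finitely based finite semigroups is $\Sigma^0_2$-complete. So is the set of words $\mathbf w$, with at most six occurrences of each letter, for which $M(\mathbf w)$ is finitely based.*
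3. *There is no computable function $f$ such that every finitely based finite semigroup $S$ has a basis in at most $f(|S|)$ variables.*

**Method.** Jackson and Lee [5] constructed continuum many monoid varieties from words containing a chain
$$x_0\cdot x_1x_0\cdot x_2x_1\cdot x_3x_2\cdots,$$
in which consecutive letters overlap in the pattern $xyxy$. Their identities reverse one further overlap, from $yz\cdots yz$ to $zy\cdots zy$. The rigidity of the chain prevents these identities from implying one another.

We give each letter three places in which to overlap another letter, so that chains become graphs with three edge colours. Overlaps of the third colour may be reversed, subject to finitely many local constraints. We construct a finite monoid whose identities express these reversals, and then choose constraints under which a solution of a Post correspondence problem forces many reversals to happen simultaneously.

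**Conventions.** Words may be empty, and substitutions may erase letters. For a set $X$ of letters, $\mathbf u[X]$ is obtained from $\mathbf u$ by deleting all other letters. If a monoid satisfies $\mathbf u\approx\mathbf v$, it satisfies $\mathbf u[X]\approx\mathbf v[X]$.

An identity $\mathbf u\approx\mathbf v$ is *balanced* if each letter occurs equally often on both sides. We then identify the $j$th occurrence of a letter in $\mathbf u$ with its $j$th occurrence in $\mathbf v$. A pair $\{x,y\}$ of distinct letters is *unstable* if $\mathbf u[x,y]\ne\mathbf v[x,y]$. A balanced identity without unstable pairs is trivial.

We work in the monoid signature, which makes no difference. Indeed, $M(\mathbf w)$ contains the submonoid $\{0,1\}$, so the two sides of each of its identities contain the same letters. Hence a semigroup basis is a monoid basis, and a finite monoid basis becomes a finite semigroup basis when closed under deletion of letters.

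## 2. Networks

A *coloured digraph* is a finite loopless digraph, with at most one arc between any two vertices, such that:

* each arc has colour 1, 2 or 3;
* each arc of colour 2 carries a *bit*, 0 or 1;
* there is no directed cycle all of whose arcs have colours in $\{1,2\}$.

It is a *network* if no vertex is incident with two arcs of the same colour. Isomorphisms preserve directions, colours and bits. Connectedness ignores directions. We write $G[X]$ for the coloured digraph induced on $X$.

An arc of colour 3 is a *switch*; we identify it with the set of its two ends. If $D$ is a set of switches of $G$, then $G^D$ is obtained by reversing the members of $D$.

Let $\mathcal F$ be a finite set of connected networks. An *$\mathcal F$-set* of a coloured digraph $G$ is a vertex set $X$ such that $G[X]$ is isomorphic to a member of $\mathcal F$. A *move* of a network $G$ is a nonempty set $D$ of switches such that no member of $D$ is contained in an $\mathcal F$-set of $G$ or in an $\mathcal F$-set of $G^D$.

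A network is *straight* if deleting its switches leaves a disjoint union of directed paths. We call $\mathcal F$

* *tame* if there is $K\ge1$ such that every move of every network contains a move of that network of size at most $K$;
* *wild* if there are straight networks with arbitrarily many switches in which the set of all switches is a move, and is the only move.

Theorem 1.1 follows at once from the next two theorems.

**Theorem A.** *From a finite set $\mathcal F$ of connected networks one can compute a word $\mathbf w_{\mathcal F}$, with at most six occurrences of each letter, such that $M(\mathbf w_{\mathcal F})$ is finitely based if $\mathcal F$ is tame, and nonfinitely based if $\mathcal F$ is wild.*

**Theorem B.** *From a Turing machine $T$ one can compute a finite set of connected networks that is tame if $T$ halts on finitely many inputs, and wild otherwise.*

Theorem A is proved in Sections 3 and 4. Theorem B is proved in Section 5, which is independent of them.

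## 3. The monoid and its identities

Fix $\mathcal F$, and fix $R\ge1$ such that each member of $\mathcal F$ has at most $R$ vertices.

### 3.1. The digraph of a word

A word is *limited* if each letter occurs in it at most six times. Let $\mathbf u$ be limited. A letter is *full* if it occurs exactly six times. For $i=1,2,3$, the *$i$th port* of a full letter $x$ is the part of $\mathbf u$ strictly between the $(2i-1)$th and the $2i$th occurrence of $x$.

Two distinct full letters $x,y$ are *twins* if $\mathbf u[x,y]$ is $(xy)^6$ or $(yx)^6$. They are *$i$-linked*, where $i\in\{1,2,3\}$, if
$$\mathbf u[x,y]=\mathbf a\,\mathbf o\,\mathbf b,\qquad \mathbf o\in\{xyxy,\ yxyx\},\qquad \mathbf a,\mathbf b\in\{xx,yy\}^*,$$
and $\mathbf a$ contains each of $x,y$ exactly $2i-2$ times. We call $\mathbf o$ their *overlap*.

A twin of $x$ occurs in all three ports of $x$. A letter $i$-linked to $x$ occurs in the $i$th port and in no other. So these four symmetric relations are mutually exclusive. Each of them, and also the relation "$y$ occurs in a port of $x$", depends only on $\mathbf u[x,y]$.

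Full letters are *adjacent* if they are twins or linked. *Distance* always refers to this adjacency relation.

Define a coloured digraph $G(\mathbf u)$ on the full letters by joining each $i$-linked pair by an arc of colour $i$, as follows.

* An arc of colour 1 or 2 starts at the letter whose first occurrence is earlier.
* An arc $x\to y$ of colour 2 has bit 0 if the overlap is $xyxy$, and bit 1 otherwise.
* An arc of colour 3 is directed $x\to y$ if the overlap is $xyxy$.

The arc between $x$ and $y$ depends only on $\mathbf u[x,y]$. A *switch of $\mathbf u$* is a switch of $G(\mathbf u)$, that is, a 3-linked pair.

### 3.2. Locked and free switches

A set $C$ of full letters is a *bundle* if
$$\mathbf u=\mathbf u_0\,\mathbf c\,\mathbf u_1\,\mathbf c\cdots\mathbf c\,\mathbf u_6$$
for a word $\mathbf c$ that lists the members of $C$ once each. The empty set and single full letters are bundles. Distinct members of a bundle are twins. Moreover:

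**(B)** If $x,x'$ belong to a bundle $C$ and $z\notin C$, then $\mathbf u[x',z]$ is obtained from $\mathbf u[x,z]$ by renaming $x$ as $x'$.

For a full letter $x$, let $N_0(x)$ consist of $x$ and its twins. For $i=1,2,3$, let $N_i(x)$ be the set of letters $i$-linked to $x$. Put $N(x)=N_0(x)\cup\dots\cup N_3(x)$. Call $x$ *clean* if

* every letter occurring in a port of $x$ belongs to $N(x)$, and
* each of $N_0(x),\dots,N_3(x)$ is a bundle.

A full letter that is not clean is *dirty*.

A switch $\{a,b\}$ of $\mathbf u$ is *locked* if at least one of the following holds:

**(L1)** some dirty letter is within distance $R$ of $a$ or of $b$;

**(L2)** $\{a,b\}$ is contained in an $\mathcal F$-set of $G(\mathbf u)$.

Otherwise the switch is *free*. A word is *rigid* if it is limited and has no free switch. Rigidity is decidable.

**Lemma 3.1.** *If $\{a,b\}$ is a locked switch of a limited word $\mathbf u$, then there is a set $X\supseteq\{a,b\}$ with $|X|\le R+5$ such that $\mathbf u[X]$ is rigid.*

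*Proof.* If (L2) holds, take the $\mathcal F$-set as $X$. Every switch of $\mathbf u[X]$ then satisfies (L2).

Suppose (L1) holds. By symmetry we may assume there is a path $a=x_0,x_1,\dots,x_d=x$ with $d\le R$ and $x$ dirty. At least one of the following occurs:

1. a letter $z\notin N(x)$ occurs in a port of $x$;
2. two distinct letters $y,y'$ of some $N_i(x)$ are not twins;
3. for two letters $y,y'$ of some $N_i(x)$ and some $j$, a letter $z\notin N_i(x)$ occurs between the $j$th occurrences of $y$ and $y'$.

Indeed, if (2) fails, then each $\mathbf u[N_i(x)]$ has the form $\mathbf c^6$. If (3) fails too, these six copies of $\mathbf c$ are factors of $\mathbf u$, so $N_i(x)$ is a bundle.

Choose one case that occurs. Let $X$ consist of $b,x_0,\dots,x_d$ and those of $y,y',z$ that appear in this case. Then $|X|\le R+5$.

From now on work in $\mathbf u[X]$. The letter $x$ is still dirty, and every letter except possibly $b$ and $z$ is within distance $R$ of $x$. So the only possible free switch is $\{b,z\}$.

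Suppose it is a free switch. Then $b$ is clean, so $a$ and $z$ lie in the bundle $N_3(b)$. Using (B), we see that $z$ is equal or adjacent to $a$ and to every letter adjacent to $a$. Hence $z$ is within distance $\max(1,d)\le R$ of $x$, a contradiction. ∎

**Lemma 3.2.** *Let $\theta$ be a substitution, and suppose that $\mathbf u$ and $\mathbf w=\mathbf p\,\theta(\mathbf u)\,\mathbf q$ are limited.*

1. *If $x$ is full in $\mathbf u$, then $\theta(x)$ has no repeated letter. Its letters occur in $\mathbf w$ only in the six copies of $\theta(x)$ arising from $x$, and they form a bundle of $\mathbf w$.*
2. *If $\{x,y\}$ is a free switch of $\mathbf u$, $a$ occurs in $\theta(x)$, and $b$ occurs in $\theta(y)$, then $\{a,b\}$ is a free switch of $\mathbf w$.*

*Proof.* Part (1) follows by counting occurrences.

For (2), define a partial map $\pi$ by setting $\pi(e)=z$ when $z$ is full in $\mathbf u$ and $e$ occurs in $\theta(z)$. By (1) it is well defined. Distinct letters with the same image are twins in $\mathbf w$. If $\pi(e)\ne\pi(e')$, then $\pi$ renames $\mathbf w[e,e']$ to $\mathbf u[\pi(e),\pi(e')]$. In particular, $\{a,b\}$ is a switch of $\mathbf w$.

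*Claim.* If $z=\pi(e)$ is clean in $\mathbf u$, then $e$ is clean in $\mathbf w$, and $N_i(e)=\pi^{-1}(N_i(z))$ for $0\le i\le3$.

The inclusions $\pi^{-1}(N_i(z))\subseteq N_i(e)$ follow from the preceding paragraph. The $j$th port of $e$ lies inside $\theta(z\mathbf rz)$, where $\mathbf r$ is the $j$th port of $z$. Since $z$ is clean, all letters in the ports of $e$ belong to $\pi^{-1}(N(z))$. Every letter adjacent to $e$ occurs in a port of $e$, and the sets $N_i(e)$ are disjoint, so the inclusions are equalities. Finally, if the bundle $N_i(z)$ is listed by $\mathbf c$, then $N_i(e)$ is a bundle listed by $\theta(\mathbf c)$. This proves the claim.

By the claim and induction on $r\le R$, every letter within distance $r$ of $\{a,b\}$ is mapped by $\pi$ to a letter within distance $r$ of $\{x,y\}$, and is clean. Thus (L1) fails for $\{a,b\}$.

Suppose that $X\supseteq\{a,b\}$ is an $\mathcal F$-set of $G(\mathbf w)$. It is connected and has at most $R$ elements, so $\pi$ is defined on $X$. We show that $\pi$ is injective on $X$. Suppose distinct $e,e'\in X$ have the same image, and choose $e''\in X$ linked to $e$. Then $\pi(e'')\neq\pi(e)$, so $e''$ is linked to $e'$ with the same colour. This is impossible because $G(\mathbf w)[X]$ is a network.

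Hence $\pi$ maps $G(\mathbf w)[X]$ isomorphically onto $G(\mathbf u)[\pi(X)]$. So $\pi(X)$ is an $\mathcal F$-set containing the free switch $\{x,y\}$, a contradiction. Thus (L2) fails too. ∎

### 3.3. The monoid

List all rigid words over a fixed alphabet of $R+5$ letters. There are finitely many. Rename them so that their alphabets are pairwise disjoint, and let $\mathbf w_{\mathcal F}$ be their product. This word is computable from $\mathcal F$.

The word $\mathbf w_{\mathcal F}$ is rigid. Indeed, letters from different factors are not adjacent, and within each factor the arcs, distances and dirty letters are unchanged. Put
$$M=M(\mathbf w_{\mathcal F}).$$

We note the following fact.

**(I)** If $M\models\mathbf u\approx\mathbf v$, $|X|\le R+5$, and $\mathbf u[X]$ is rigid, then $\mathbf u[X]=\mathbf v[X]$.

To see this, erase the letters outside $X$ and rename $X$ injectively so that $\mathbf u[X]$ becomes a factor of $\mathbf w_{\mathcal F}$. A nonzero element of $M$ is represented by only one word.

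Call an identity between limited words *admissible* if it is balanced and each of its unstable pairs is a free switch of both sides.

**Proposition 3.3.** *Let $\mathbf u$ be limited. Then $M\models\mathbf u\approx\mathbf v$ if and only if $\mathbf u\approx\mathbf v$ is admissible.*

*Proof.* Suppose $M\models\mathbf u\approx\mathbf v$. Applying (I) to single letters shows that the identity is balanced, so $\mathbf v$ is limited. If $\{x,y\}$ is not a switch of $\mathbf u$, then $\mathbf u[x,y]$ is rigid, and the pair is stable by (I). A locked switch of $\mathbf u$ is stable by Lemma 3.1 and (I). The same applies to $\mathbf v$, so the identity is admissible.

Conversely, let $\mathbf u\approx\mathbf v$ be admissible, and suppose that an assignment in $M$ gives its sides different values. No letter of the identity is assigned $0$, so the assignment is given by a substitution $\theta$. One of the two values is nonzero. By symmetry, assume
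$$\mathbf w_{\mathcal F}=\mathbf p\,\theta(\mathbf u)\,\mathbf q .$$
Since $\theta(\mathbf u)\ne\theta(\mathbf v)$, some unstable pair consists of two letters not erased by $\theta$. This pair is a free switch of $\mathbf u$. By Lemma 3.2, $\mathbf w_{\mathcal F}$ has a free switch, contradicting its rigidity. ∎

We shall also use an immediate consequence of the definition of admissibility.

**(S)** The two sides of an admissible identity have the same twins, the same $i$-linked pairs, and the same relation "$y$ occurs in a port of $x$". Their digraphs can differ only in the directions of unstable switches.

An unstable switch need not change direction, since the part of $\mathbf u[x,y]$ preceding the overlap may be what changes.

## 4. Proof of Theorem A

### 4.1. The tame case

Call an admissible identity $\mathbf u\approx\mathbf v$ with $d\ge1$ unstable pairs *reduced* if

**(R1)** every letter $x$ within distance $R$ of an unstable pair satisfies $|N_i(x)|\le1$ for $0\le i\le 3$; and

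**(R2)** $|\mathbf u|\le24\cdot4^{R+1}d$.

**Lemma 4.1.** *Every nontrivial admissible identity follows from a reduced identity with no more unstable pairs.*

*Proof.* Let $\mathbf u\approx\mathbf v$ be nontrivial and admissible. Let $B_r$ be the set of letters within distance $r$ of an unstable pair. By (S), the sets $B_r$ and $N_i(x)$ are the same for both sides. Every letter of $B_R$ is clean in both sides.

*Step 1: a partition of $B_{R+1}$.* The nonempty sets $N_i(x)$ with $x\in B_R$ are bundles of both words, and their union is $B_{R+1}$. We show that any two are equal or disjoint.

Let $C=N_i(x)$ and $y\in C\cap N_j(x')$, where $x,x'\in B_R$. If $x'\in C$, then $y$ is $x'$ or a twin of $x'$, so $j=0$ and $C\subseteq N_0(x')$. If $x'\notin C$, then $C\subseteq N_j(x')$ by (B). The reverse inclusion follows by symmetry.

Call these sets *classes*. Twins form stable pairs, so each class is listed by the same word in $\mathbf u$ and in $\mathbf v$. Choose a set $Y$ containing one representative of each class.

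*Step 2: a shorter identity.* An occurrence of a letter outside $B_{R+1}$ is preceded by the same occurrences in $\mathbf u$ and in $\mathbf v$, because this letter belongs to no unstable pair. Hence
$$\mathbf u=\mathbf g_0\mathbf u_1\mathbf g_1\cdots\mathbf u_k\mathbf g_k,\qquad
\mathbf v=\mathbf g_0\mathbf v_1\mathbf g_1\cdots\mathbf v_k\mathbf g_k,$$
where the $\mathbf u_j$ and $\mathbf v_j$ are the maximal nonempty factors over $B_{R+1}$, and $\mathbf u_j$ and $\mathbf v_j$ consist of the same occurrences. With new letters $t_1,\dots,t_{k-1}$, put
$$\bar{\mathbf u}=\mathbf u_1[Y]\,t_1\cdots t_{k-1}\,\mathbf u_k[Y],\qquad
\bar{\mathbf v}=\mathbf v_1[Y]\,t_1\cdots t_{k-1}\,\mathbf v_k[Y].$$

Let $\theta$ send each $t_j$ to $\mathbf g_j$ and each representative to the word listing its class. Then $\mathbf u=\mathbf g_0\theta(\bar{\mathbf u})\mathbf g_k$ and $\mathbf v=\mathbf g_0\theta(\bar{\mathbf v})\mathbf g_k$. So $\bar{\mathbf u}\approx\bar{\mathbf v}$ is nontrivial and implies $\mathbf u\approx\mathbf v$. It is balanced, and its unstable pairs are exactly the original unstable pairs contained in $Y$.

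*Step 3: admissibility and (R1).* Let $x$ be within distance $R$ of an unstable pair in $\bar{\mathbf u}$. Then $x\in Y\cap B_R$. Its ports in $\mathbf u$ contain only letters of $N(x)\subseteq B_{R+1}$, so its ports in $\bar{\mathbf u}$ contain only letters of $N(x)\cap Y$. Each set $N_i(x)\cap Y$ has at most one element. Thus $x$ is clean in $\bar{\mathbf u}$, and (R1) holds.

Also $G(\bar{\mathbf u})=G(\mathbf u)[Y]$, so no unstable pair lies in an $\mathcal F$-set of $G(\bar{\mathbf u})$. Therefore the unstable pairs are free switches of $\bar{\mathbf u}$. The same argument applies to $\bar{\mathbf v}$.

*Step 4: (R2).* Let $d$ be the number of unstable pairs of $\bar{\mathbf u}\approx\bar{\mathbf v}$. By (B), replacing letters by their representatives sends unstable pairs to unstable pairs, and adjacent letters to equal or adjacent letters. Hence in $\bar{\mathbf u}$ every letter of $Y$ is within distance $R+1$ of an unstable pair.

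By (R1), the letters within distance $R$ have at most three neighbours each. So $|Y|\le2d\cdot4^{R+1}$. Each $\mathbf u_j[Y]$ is nonempty, so $|\bar{\mathbf u}|\le12|Y|$. This gives (R2). ∎

**Lemma 4.2.** *Let $\mathcal F$ be tame with constant $K$, and let $\mathbf u\approx\mathbf v$ be reduced with $d>K$ unstable pairs. Then there is a word $\mathbf z$ such that $\mathbf u\approx\mathbf z$ and $\mathbf z\approx\mathbf v$ are admissible and each has fewer than $d$ unstable pairs.*

*Proof.* Let $D$ be the set of unstable pairs, and let $B$ be the set of letters within distance $R$ of them. By (R1), $H=G(\mathbf u)[B]$ is a network. In particular, the members of $D$ are pairwise disjoint. Choose $E\subseteq D$ as follows.

* *Case 1.* Some member of $D$ has the same direction in $G(\mathbf u)$ and $G(\mathbf v)$. Let $E$ consist of that member alone.
* *Case 2.* There is no such member. Then $G(\mathbf v)[B]=H^D$, and $D$ is a move of $H$ by admissibility. Let $E\subseteq D$ be a move of $H$ with $|E|\le K$.

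In both cases $\varnothing\ne E\ne D$.

Order two occurrences as in $\mathbf v$ if their letters form a member of $E$, and as in $\mathbf u$ otherwise. The letters of any three occurrences include at most one member of $D$. So the three occurrences are ordered either entirely as in $\mathbf u$ or entirely as in $\mathbf v$. The relation is therefore a linear order, and it defines a word $\mathbf z$. The identities $\mathbf u\approx\mathbf z$ and $\mathbf z\approx\mathbf v$ are balanced, with sets of unstable pairs $E$ and $D\setminus E$ respectively.

It remains to show that the members of $D$ are free switches of $\mathbf z$. Each two-letter restriction of $\mathbf z$ agrees with that of $\mathbf u$ or that of $\mathbf v$. By (S), $\mathbf z$ has the same twins, the same $i$-linked pairs, and the same relation "$y$ occurs in a port of $x$" as $\mathbf u$. For $x\in B$, the sets $N_i(x)$ have at most one element and so are bundles of $\mathbf z$. Hence all letters of $B$ are clean in $\mathbf z$, and (L1) fails.

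Suppose that an $\mathcal F$-set $X$ of $G(\mathbf z)$ contains a member of $D$. Then $X\subseteq B$. In Case 1 we have $G(\mathbf z)[B]=H$. In Case 2 we have $G(\mathbf z)[B]=H^E$, and $X$ contains no member of $E$ because $E$ is a move. In both cases $G(\mathbf z)[X]=G(\mathbf u)[X]$. So a member of $D$ is locked in $\mathbf u$, a contradiction. ∎

**Proposition 4.3.** *If $\mathcal F$ is tame, then $M$ is finitely based.*

*Proof.* Let $\Sigma$ consist of the admissible identities whose sides have length at most $24\cdot4^{R+1}K$, taken up to renaming of letters. This is a finite set of identities of $M$.

Every admissible identity follows from $\Sigma$, by induction on the number of unstable pairs. If there are none, the identity is trivial. Otherwise Lemma 4.1 lets us assume that it is reduced. If it has at most $K$ unstable pairs, it belongs to $\Sigma$. If it has more, Lemma 4.2 and the induction hypothesis apply.

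To handle words that are not limited, we follow Jackson and O. Sapir [6] and add the identities
$$xt_1xt_2xt_3xt_4xt_5xt_6x\approx x^7t_1t_2t_3t_4t_5t_6,\qquad x^7t\approx tx^7,\qquad x^8\approx x^7. \tag{1}$$
They hold in $M$: they become trivial if $x=1$, and otherwise both sides are $0$.

Let $M\models\mathbf u\approx\mathbf v$. By (I), the same letters $x_1,\dots,x_r$ occur more than six times on each side. Let $Z$ be the set of remaining letters. The identities (1) imply
$$\mathbf u\approx x_1^7\cdots x_r^7\,\mathbf u[Z],\qquad \mathbf v\approx x_1^7\cdots x_r^7\,\mathbf v[Z].$$
The identity $\mathbf u[Z]\approx\mathbf v[Z]$ holds in $M$, so it is admissible by Proposition 3.3. Thus $\Sigma$ together with (1) is a basis for $M$. ∎

### 4.2. The wild case

**Proposition 4.4.** *If $\mathcal F$ is wild, then $M$ is nonfinitely based.*

*Proof.* Suppose $M$ has a basis in which each identity has at most $n$ letters. Choose a straight network $G$ whose set $D$ of switches is its only move and satisfies $|D|>n$.

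List the vertices of $G$ path by path, following the direction of each path. For $i=1,2,3$, form a word $\mathbf b_i$ by going through this list and writing, at a vertex $x$:

* $xx$, if $x$ is incident with no arc of colour $i$;
* $xyxy$, if there is an arc $x\to y$ of colour $i$, except that we write $yxyx$ if $i=2$ and the arc has bit 1;
* nothing, if $x$ is the head of an arc of colour $i$.

Put $\mathbf u=\mathbf b_1\mathbf b_2\mathbf b_3$. Arcs of colour 1 join consecutive vertices of the list, so the first occurrences in $\mathbf u$ follow the order of the list. Thus $G(\mathbf u)=G$. Every letter of $\mathbf u$ is full and clean, and there are no twins.

Obtain $\mathbf v$ by replacing each block $xyxy$ of $\mathbf b_3$ by $yxyx$. Then $G(\mathbf v)=G^D$, every letter of $\mathbf v$ is clean, and the unstable pairs of $\mathbf u\approx\mathbf v$ are the members of $D$. Since $D$ is a move, this identity is admissible and so holds in $M$.

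Now let $\mathbf z$ be any word with $M\models\mathbf u\approx\mathbf z$. By Proposition 3.3 and (S), $\mathbf z$ is limited and has no twins, and $G(\mathbf z)=G^E$ for some set $E$ of unstable pairs. By admissibility, $E$ is empty or a move. So $G(\mathbf z)$ is $G$ or $G^D$.

A derivation of $\mathbf u\approx\mathbf v$ from the basis must therefore contain a step from
$$\mathbf z=\mathbf p\,\theta(\mathbf s)\,\mathbf q\qquad\text{to}\qquad\mathbf z'=\mathbf p\,\theta(\mathbf s')\,\mathbf q$$
with $G(\mathbf z)=G$ and $G(\mathbf z')=G^D$. Here $\mathbf s\approx\mathbf s'$ is an identity of $M$ with at most $n$ letters. After deleting from it the letters that $\theta$ erases, we may assume that $\theta$ erases none of its letters. Then $\mathbf s$ is limited, so $\mathbf s\approx\mathbf s'$ is admissible.

Fix $\{a,b\}\in D$, and let $Z$ be the set of letters of $\mathbf s$ whose images contain $a$ or $b$. Since $\mathbf z[a,b]\ne\mathbf z'[a,b]$, we have $\mathbf s[Z]\ne\mathbf s'[Z]$. So $Z$ contains an unstable pair, and hence a letter $x$ that is full in $\mathbf s$. Since $\mathbf z$ has no twins, Lemma 3.2(1) shows that $\theta(x)$ is a single letter. This letter is $a$ or $b$.

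The members of $D$ are disjoint, so $\mathbf s$ has at least $|D|>n$ distinct letters, a contradiction. ∎

This completes the proof of Theorem A.

## 5. Proof of Theorem B

### 5.1. A correspondence problem

We use the standard encoding of computations in Post's correspondence problem [11]. We include the proof because the number of solutions matters.

**Lemma 5.1.** *From a Turing machine $T$ one can compute finite alphabets $A,\Gamma$, nonerasing morphisms $g,h\colon A^*\to\Gamma^*$, and words $\sigma,\tau\in\Gamma^+$, such that the solutions $w\in A^*$ of*
$$\sigma\,g(w)=h(w)\,\tau \tag{2}$$
*are in bijection with the inputs on which $T$ halts.*

*Proof.* We may assume that $T$ is deterministic, has a one-way infinite tape whose left end it never crosses, and halts exactly on entering a state $f$. Let $q_0$ be its initial state and $\square$ its blank symbol. The input $n$ is written $\mathtt I^n$.

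Add new states $p,e$ and an end marker $\triangleleft$. Consider the following rewriting rules, where $a,b,c$ denote tape symbols:

* $p\to p\mathtt I$ and $p\to q_0$;
* $qa\to bq'$ for each instruction $(q,a)\mapsto(q',b,\text{right})$;
* $cqa\to q'cb$ for each instruction $(q,a)\mapsto(q',b,\text{left})$ and each $c$;
* $q\triangleleft\to q\square\triangleleft$ for each state $q\ne f$ of $T$;
* $fa\to af$ and $ae\to e$ for each $a$, and $f\triangleleft\to e$.

Each side of each rule contains exactly one state. Starting from $p\triangleleft$, the system chooses an input and then proceeds deterministically. It reaches the word $e$, to which no rule applies, exactly when $T$ halts on that input. So the derivations from $p\triangleleft$ to $e$ are in bijection with the halting inputs.

Let $\Delta$ consist of the tape symbols, $\triangleleft$, and a new symbol $\#$. Let $\Gamma$ consist of $\Delta$ and the states. Let $A$ consist of $\Delta$ and one letter for each rule. Both $g$ and $h$ fix $\Delta$ pointwise. For a rule $\rho=(\ell\to r)$, put $h(\rho)=\ell$ and $g(\rho)=r$. Finally put $\sigma=p\triangleleft\#$ and $\tau=\#e$.

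Write $w=w_1\#\cdots\#w_k$ with no $\#$ in any $w_i$. Then (2) says that
$$h(w_1)=p\triangleleft,\qquad g(w_i)=h(w_{i+1})\quad(1\le i<k),\qquad g(w_k)=e.$$
Counting states shows inductively that each $w_i$ contains exactly one rule letter. Thus $w_i$ specifies one rewriting step from $h(w_i)$ to $g(w_i)$. So solutions correspond bijectively to derivations from $p\triangleleft$ to $e$. ∎

### 5.2. The set $\mathcal F$

Take the data of Lemma 5.1 and a new symbol $\star$. Fix an injective code $\kappa$ of $A\cup\Gamma\cup\{\star\}$ by binary words of one common length.

Let $G$ be any network. Call an arc of colour 2 a *cell*. A cell $c'$ *follows* a cell $c$ if an arc of colour 1 goes from the head of $c$ to the tail of $c'$. Each cell follows at most one cell and is followed by at most one cell, and this relation has no cycles. A *track* is a sequence of cells, each following the previous one.

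For a word $z=z_1\cdots z_k$ over $A\cup\Gamma\cup\{\star\}$, write $c\xrightarrow{z}c'$ if there is a track with first cell $c$ and last cell $c'$ whose bits read
$$\varepsilon\,\kappa(z_1)\,\varepsilon\,\kappa(z_2)\cdots\varepsilon\,\kappa(z_k)\,\varepsilon,$$
where $\varepsilon$ is the bit of $c$. For empty $z$ this means $c=c'$. Clearly $c\xrightarrow{z}c'\xrightarrow{z'}c''$ implies $c\xrightarrow{zz'}c''$. Since tracks cannot branch, we also have the following.

**(U)** If $c\xrightarrow{z}c'$ and $c\xrightarrow{z'}c''$, then one of $z,z'$ is a prefix of the other, and $z=z'$ implies $c'=c''$. The dual statement, with suffixes, holds for tracks with a common last cell.

Let $c$ be a cell with bit 0 and $d$ a cell with bit 1. A switch joining their tails, if there is one, is denoted $[c,d]$. A switch joining their heads is denoted $\langle c,d\rangle$. These switches are called *rungs*. Each vertex lies on at most one cell, so a switch is a rung in at most one way. A rung is *on* if it is directed from $c$ to $d$, and *off* otherwise.

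Define a relation $P\Rightarrow Q$, read "$P$ forces $Q$", on the rungs of $G$ by four rules.

**(F1)** $[c,d]\Rightarrow[c',d']$ if $c\xrightarrow{a}c'$ and $d\xrightarrow{g(a)}d'$ for some $a\in A$.

**(F2)** $[c,d']\Rightarrow\langle c,d\rangle$ if $d\xrightarrow{\tau}d'$, and $c\xrightarrow{\star}c^+$ for some cell $c^+$.

**(F3)** $\langle c',d'\rangle\Rightarrow\langle c,d\rangle$ if $c\xrightarrow{a}c'$ and $d\xrightarrow{h(a)}d'$ for some $a\in A$.

**(F4)** $\langle c,d\rangle\Rightarrow[c,d']$ if $d\xrightarrow{\sigma}d'$, and $c^-\xrightarrow{\star}c$ and $d^-\xrightarrow{\star}d$ for some cells $c^-,d^-$.

Thus forcing runs forward along two tracks using $g$, turns round, and runs back using $h$. It does not depend on the directions of switches.

The *support* of a forcing $P\Rightarrow Q$ is the set of vertices of the tracks named in its rule. The support contains $P$ and $Q$, induces a connected network, and has size bounded by a computable constant. The forcing is *violated* if $P$ is on and $Q$ is off.

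Let $\mathcal F$ consist, up to isomorphism, of all networks whose whole vertex set is the support of a violated forcing. This is a computable finite set of connected networks. Each rule asserts only the presence of certain arcs within the support. Therefore:

**(V)** In every network, the $\mathcal F$-sets are exactly the supports of violated forcings.

**Lemma 5.2.** *In any network, each rung forces at most one rung and is forced by at most one rung. Every simple directed cycle of the forcing relation has length $2|w|+2$ for some solution $w$ of (2).*

*Proof.* Consider a rung whose cell with bit 0 is $c$. By (U), at most one symbol can be read forward from $c$, and at most one can be read into $c$.

The symbol read forward determines which of (F1), (F2) can lead out of $[c,d]$, and which of (F3), (F2) can lead into $\langle c,d\rangle$. The symbol read into $c$ determines which of (F3), (F4) can lead out of $\langle c,d\rangle$, and which of (F1), (F4) can lead into $[c,d]$. In each case the kind of the other rung and its cell with bit 0 are determined. So one of its ends is determined, and hence so is the rung. This proves the first assertion.

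A cycle cannot use only (F1) or only (F3), because the relation "follows" has no cycles. So it uses both (F2) and (F4). Start at a rung $\langle c_0,d_0\rangle$ from which the cycle takes an (F4) step. After this step it takes zero or more (F1) steps to a rung $[c,d]$, and then an (F2) step. It then takes zero or more (F3) steps to a rung $\langle c_0',d_0'\rangle$ from which it next takes an (F4) step. Hence, for some $w,w'\in A^*$,
$$c_0\xrightarrow{w}c,\qquad d_0\xrightarrow{\sigma g(w)}d,\qquad c_0'\xrightarrow{w'}c,\qquad d_0'\xrightarrow{h(w')\tau}d.$$

By (F4), the symbol $\star$ can be read into each of $c_0,d_0,c_0',d_0'$. By (U), one of $\star w$ and $\star w'$ is a suffix of the other. Since $\star\notin A$, we get $w=w'$, and so $c_0=c_0'$. In the same way $\sigma g(w)=h(w')\tau$, so $w$ solves (2).

The rungs $\langle c_0,d_0\rangle$ and $\langle c_0',d_0'\rangle$ share a vertex and so coincide. Thus the cycle closes after $2|w|+2$ steps. ∎

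### 5.3. Finitely many solutions

**Proposition 5.3.** *If (2) has finitely many solutions, then $\mathcal F$ is tame.*

*Proof.* Choose $K\ge1$ with $2|w|+2\le K$ for every solution $w$. Let $D$ be a move of a network $G$. By (V), no forcing $P\Rightarrow Q$ with $P\in D$ or $Q\in D$ is violated in $G$ or in $G^D$.

It suffices to find a nonempty $E\subseteq D$ with $|E|\le K$ such that no forcing $P\Rightarrow Q$ with $P\in E$ or $Q\in E$ is violated in $G^E$. For then every forcing violated in $G^E$ is also violated in $G$. So every $\mathcal F$-set of $G^E$ is an $\mathcal F$-set of $G$. No $\mathcal F$-set of $G$ contains a member of $D$, so $E$ is a move.

If $D$ contains a switch that is not a rung, let $E$ consist of that switch. Otherwise write $D=D_0\cup D_1$, where the members of $D_0$ are off in $G$ and those of $D_1$ are on. There are three cases.

* *One of $D_0,D_1$ contains a cycle of the forcing relation.* Let $E$ be such a cycle. By Lemma 5.2, $|E|\le K$, and a forcing with one rung in $E$ has both rungs in $E$. These rungs are both on or both off in $G^E$.
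* *Neither contains a cycle, and $D_0\ne\varnothing$.* Choose $P\in D_0$ that forces no member of $D_0$, and let $E=\{P\}$. Since $P$ is on in $G^E$, we need only check forcings $P\Rightarrow Q$. Such a $Q$ is on in $G^D$ and is not in $D_0$. So it is on in $G$ and in $G^E$.
* *$D=D_1$ contains no cycle.* Choose $Q\in D$ that is forced by no member of $D$, and let $E=\{Q\}$. Since $Q$ is off in $G^E$, we need only check forcings $P\Rightarrow Q$. Such a $P$ is off in $G^D$ and is not in $D$. So it is off in $G^E$.

In each case $E$ has the required property. ∎

### 5.4. Infinitely many solutions

**Proposition 5.4.** *If (2) has infinitely many solutions, then $\mathcal F$ is wild.*

*Proof.* Let $w=a_1\cdots a_k$ be a solution, and write $\sigma g(w)=h(w)\tau=z_1\cdots z_m$. Take two disjoint directed paths, with arcs alternately coloured 2 and 1, that form tracks
$$c^-\xrightarrow{\star}c_0\xrightarrow{a_1}c_1\xrightarrow{a_2}\cdots\xrightarrow{a_k}c_k\xrightarrow{\star}c^+,$$
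$$d^-\xrightarrow{\star}d_0\xrightarrow{z_1}d_1\xrightarrow{z_2}\cdots\xrightarrow{z_m}d_m .$$
Here the cells $c_i$ have bit 0 and the cells $d_j$ have bit 1. For $0\le i\le k$, add the rungs
$$P_i=[\,c_i,\ d_{|\sigma g(a_1\cdots a_i)|}\,],\qquad Q_i=\langle\, c_i,\ d_{|h(a_1\cdots a_i)|}\,\rangle,$$
all of them off. Since $g$ and $h$ are nonerasing, these switches are pairwise disjoint. We obtain a straight network $G$ with $2k+2$ switches, in which
$$P_0\Rightarrow P_1\Rightarrow\cdots\Rightarrow P_k\Rightarrow Q_k\Rightarrow\cdots\Rightarrow Q_0\Rightarrow P_0 .$$

No forcing is violated when all rungs are off, or when all are on. By (V), the set $D$ of all switches is a move.

If $\varnothing\ne E\subsetneq D$, then the displayed cycle has a step $P\Rightarrow Q$ with $P\in E$ and $Q\notin E$. This forcing is violated in $G^E$, and its support contains $P$. So $E$ is not a move, and $D$ is the only move.

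Since there are infinitely many solutions, $k$ can be arbitrarily large. ∎

Lemma 5.1 and Propositions 5.3 and 5.4 prove Theorem B. Theorem 1.1 follows, with $\mathbf w_T=\mathbf w_{\mathcal F}$.

## 6. Proof of Corollary 1.2

The set of Turing machines that halt on only finitely many inputs is $\Sigma_2^0$-complete [18, Chapter IV]. The multiplication table of $M(\mathbf w_T)$ is computable from $T$. So Theorem 1.1 shows that the finite basis problem is $\Sigma^0_2$-hard for each of the classes in question. This gives part (1) and the hardness in part (2).

For the remaining assertions we use a theorem of M. Sapir [13]. Write $\operatorname{var}S$ for the variety generated by $S$.

> A finite semigroup $S$ is finitely based if and only if there is a finite set of identities such that the finite semigroups satisfying them are exactly the finite members of $\operatorname{var}S$.

Membership of a finite semigroup in $\operatorname{var}S$ is decidable, because the finitely generated free objects of $\operatorname{var}S$ are finite and computable [3]. So Sapir's condition has the form "there exists a finite set of identities such that, for every finite semigroup, a decidable statement holds". It is therefore $\Sigma_2^0$, which proves part (2).

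For part (3), recall that from $S$ and $n$ one can compute a finite set $\Lambda_n(S)$ of identities of $S$ that implies all identities of $S$ in at most $n$ variables [3]; see also [4, Chapter V, §4]. Suppose a computable bound $f$ existed. By Sapir's theorem, $S$ would be finitely based if and only if every finite semigroup satisfying $\Lambda_{f(|S|)}(S)$ belonged to $\operatorname{var}S$. The nonfinitely based finite semigroups would then be recursively enumerable, contrary to part (1). ∎
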